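\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Fock}{\mathbf{F}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\sq}{\mathsf{q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
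\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inc}{in}

\begin{document}

\title{Instanton Moduli Spaces and Gelfand-Fuks Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The most basic map space attached to the double affine Grassmannian of $SL_2$ is the moduli space $M_k$ of framed $SU(2)$ instantons of charge $k$ on $S^4$. We determine its rational cohomology ring and weight filtration for every $k$. The answer is the homology of the Lie algebra of vector fields on the line with a double zero at the origin, with coefficients in the symmetric powers of a module of quadratic differentials. As an application, we find the exact range of the Atiyah-Jones theorem with rational coefficients: the first unstable class lies in degree $4\lfloor k/2\rfloor+3$. The proof computes the direct image of the constant sheaf in the Uhlenbeck compactification, using the action of the Virasoro algebra on Fermionic Fock space.
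\end{abstract}

\maketitle

\section{Introduction}

\subsection{Map Spaces in the Affine Case}
For an affine Kac-Moody group, intersections of orbits in the affine Grassmannian are studied through spaces of based maps from $\mathbb{P}^1$ to flag schemes \cite{BFG}. The double MV cycles of Muthiah \cite{Mu} are the irreducible components of such spaces. Components record only the top homology. The last open problem in \cite{Mu} asks for finer information, enough to count points and to account for the shape of the affine Gindikin-Karpelevich formula. That formula has a factor with no counterpart in finite type. For $\widehat{SL}_2$ over $\mathbb{F}_\sq$, the factor is
\begin{align}\label{Correction}
\prod_{n\ge1}\frac{1-\sq^{-1}z^n}{1-\sq^{-2}z^n},\qquad z=e^{-\delta}.
\end{align}

Braverman, Finkelberg, and Kazhdan \cite{BFK} traced this factor to the boundary of the Uhlenbeck compactification. The local model for that boundary comes from the space $M_k$ of based maps of degree $k$ from $\mathbb{P}^1$ to the thick affine Grassmannian of $SL_2$. In this paper we describe the contribution of the boundary at the level of sheaves, and we use the description to compute the cohomology of $M_k$.

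\subsection{Instantons}
By theorems of Atiyah \cite{At} and Donaldson \cite{Do}, $M_k$ is also the moduli space of framed $SU(2)$ instantons of charge $k$ on $S^4$. It is a smooth complex variety of dimension $4k$. The study of its topology goes back to Atiyah and Jones \cite{AJ}. Let us list the results closest to ours.

\begin{itemize}
\item Atiyah and Jones constructed a map $M_k\to\Omega^3_kS^3$ and conjectured that it is an equivalence in a range that grows with $k$. Taubes \cite{Ta} proved the statement in the limit $k\to\infty$. Boyer, Hurtubise, Mann, and Milgram \cite{BHMM} proved the conjecture, with range $\lfloor k/2\rfloor-2$.
\item The space $M_1$ is homotopy equivalent to $SO(3)$, and Hattori \cite{Ha} described the topology in charge $2$. Boyer and Mann \cite{BM} constructed homology classes using loop space operations.
\item The cohomology of the Gieseker space and the intersection cohomology of the Uhlenbeck space are known \cite{Ba,BFG,NY}. These determine the number of points of $M_k$ over a finite field. They do not determine its Betti numbers, because the cohomology of $M_k$ is not pure.
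\item The equivariant cohomology of the Gieseker and Uhlenbeck spaces carries an action of the Virasoro algebra. This is the AGT relation, proved by Schiffmann-Vasserot \cite{SV} and Maulik-Okounkov \cite{MO}, and extended by Braverman-Finkelberg-Nakajima \cite{BFN}.
\end{itemize}

To our knowledge, the cohomology of $M_k$ itself has not been determined for general $k$, even with rational coefficients.

\subsection{Vector Fields on the Line}
Let $\fv=z^2\Q[z]\partial_z$, the Lie algebra often denoted $L_1$. Let $\cQ=z^{-1}\Q[z]\,dz^2$ be the $\fv$-module of quadratic differentials with at most a simple pole. They have bases $e_n=z^{n+1}\partial_z$ and $f_j=z^{j-2}dz^2$, for $n,j\ge1$, and
\begin{align*}
[e_m,e_n]=(n-m)\,e_{m+n},\qquad e_n f_j=(j+2n)\,f_{j+n}.
\end{align*}
We give $e_n$ and $f_n$ the {\bf charge} $n$. The Gelfand-Fuks homology $H_*(\fv,\Sym^m\cQ)$ is the homology of $\Lambda^*\fv\otimes\Sym^m\cQ$ with the Chevalley-Eilenberg differential
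\begin{align}\label{CE}
\begin{split}
\partial(x_1\wedge\dots\wedge x_q\otimes v)={}&\sum_{i<j}(-1)^{i+j}[x_i,x_j]\wedge\cdots\widehat{x_i}\cdots\widehat{x_j}\cdots\otimes v\\
&+\sum_i(-1)^i\,x_1\wedge\cdots\widehat{x_i}\cdots\wedge x_q\otimes x_iv.
\end{split}
\end{align}
A subscript $k$ will denote the part of charge $k$. That part of the complex is finite dimensional, with an explicit integer differential.

\subsection{Main Results}

\begin{Theorem}\label{MainTheorem}
For all $k$ and $i$ there is an isomorphism
\begin{align*}
H^i(M_k,\Q)\;\cong\bigoplus_{4(k-m)-q=i}H_q(\fv,\Sym^m\cQ)_k .
\end{align*}
The summand indexed by $(q,m)$ is the graded piece of weight $4(k-m)$ for the weight filtration.
\end{Theorem}

The second result draws out the topological consequences.

\begin{Theorem}\label{BettiTheorem}
Let $k\ge1$.
\begin{enumerate}
\item $H^i(M_k,\Q)=0$ for $0<i\le 2k$ and for $i\ge 4k$. In particular, every cup product of classes of positive degree is zero.
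\item Let $0<i<8k/3+2$. Then $H^i(M_k,\Q)$ is one dimensional if $i\equiv3 \pmod 4$ and $i>2k$. It is zero otherwise.
\item The top weight piece $\gr^W_{4k}H^{4k-q}(M_k,\Q)$ is one dimensional if $k$ is one of the pentagonal numbers $(3q^2\pm q)/2$. It is zero otherwise.
\end{enumerate}
\end{Theorem}

Theorem \ref{MainTheorem} and part (1) together determine the cohomology ring. Here are the first Poincar\'e polynomials:
\begin{align*}
\begin{array}{c|ccccc}
k&1&2&3&4&5\\ \hline
\sum_i b_i(M_k)\,t^i&1+t^3&1+t^7&1+t^7&1+t^{11}&1+t^{11}+t^{15}+t^{18}
\end{array}
\end{align*}

The space $\Omega^3_kS^3$ has the rational homology of a point, so we obtain the sharp rational form of the Atiyah-Jones theorem.

\begin{Corollary}
The map $M_k\to\Omega^3_kS^3$ is an isomorphism on rational homology in all degrees less than $4\lfloor k/2\rfloor+3$. It is not injective in that degree.
\end{Corollary}

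Both theorems come from a statement about sheaves, Theorem \ref{SheafTheorem}. Let $j$ be the inclusion of $M_k$ in its Uhlenbeck compactification. We show that the perverse cohomology sheaves of $j_*\Q$ are the terms of a Chevalley-Eilenberg complex, and that their connecting morphisms are its differentials.

\subsection{Heuristic Motivation}
On the Uhlenbeck boundary, some of the charge of an instanton concentrates at points of $\A^2$. A point of multiplicity $n$ contributes one odd class to $j_*\Q$, and this class plays the role of $e_n$. Two points can merge, which gives the bracket. A point can also spread out into an instanton, which gives an action on intersection cohomology. The same pattern occurs for configuration spaces \cite{To,Kn}, and that analogy suggested the method.

This picture also gives a meaning to the factor (\ref{Correction}). It is the graded trace of Frobenius on the exterior algebra of $\fv\otimes H^*_c(\mathbb{G}_m)$, when $e_n$ is given the weight $\sq^{-2}z^n$. Here $\mathbb{G}_m$ is the curve along which charge concentrates in \cite{BFK}. We will not use this interpretation.

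\subsection{Remarks on Open Problems}
Theorem \ref{MainTheorem} reduces every Betti number to explicit linear algebra, but we do not have a closed formula outside the range of Theorem \ref{BettiTheorem}. Up to a shift of charge, $H_*(\fv,\Sym^m\cQ)$ has the same graded Euler characteristic as the homology of the subalgebra $z^{m+2}\Q[z]\partial_z$, which was computed by Goncharova \cite{Go}. We do not know whether the groups themselves agree. Homology with related coefficients was studied by Feigin and Fuks \cite{FF}.

We treat only the group $SU(2)$, and only rational coefficients. For other groups, we expect a classical $W$-algebra to replace $\fv$. It also remains to carry out the computation for maps to the full flag scheme, where the double MV cycles live.

\subsection{Organization of the Paper}
Section 2 reviews the Gieseker and Uhlenbeck spaces. In section 3 we realize the Virasoro generators as morphisms of sheaves and compute their non-equivariant limits. Section 4 computes the perverse cohomology of $j_*\Q$. Sections 5 and 6 prove Theorems \ref{MainTheorem} and \ref{BettiTheorem}.

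\section{Preliminary Notions}

\subsection{Terminology}
Varieties are complex, sheaves have rational coefficients, and all functors are derived. We write $\pH^q$ for perverse cohomology. Weights refer to Saito's mixed Hodge modules \cite{Sa}. In particular, a pure Hodge module is a direct sum of intersection cohomology sheaves.

We will use the {\bf contraction principle}. Suppose $\C^*$ contracts an affine variety $X$ to a point $0$, and a complex $P$ is constructible for an invariant stratification. Then $H^*(X,P)$ is the stalk of $P$ at $0$, and $H^*_c(X,P)$ is its costalk. It follows that both are pure when $P$ is pure.

\subsection{Gieseker and Uhlenbeck Spaces}
An {\bf ADHM datum} of charge $k$ consists of $B_1,B_2\in\mathrm{End}(\C^k)$, $I:\C^2\to\C^k$, and $J:\C^k\to\C^2$, with $[B_1,B_2]+IJ=0$. It is {\bf stable} if no proper subspace invariant under $B_1,B_2$ contains the image of $I$. It is {\bf costable} if no nonzero invariant subspace lies in $\ker J$.

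The {\bf Gieseker space} $\cG_k$ is the quotient of the set of stable data by $GL_k$. It classifies framed torsion-free sheaves of rank two on $\mathbb{P}^2$, and it carries a tautological bundle $\cV$ of rank $k$. The open subset of costable data is $M_k$. The {\bf Uhlenbeck space} $\cU_k$ is the affine quotient of the set of all data. Scaling contracts it to a point $0$. We need the following standard facts \cite{Nak1,NY,Ba,BFG}.

\begin{itemize}
\item $\cG_k$ is smooth and connected of dimension $4k$. The map $\pi:\cG_k\to\cU_k$ is projective and semismall, and it is an isomorphism over $M_k$.
\item Adding points of $\A^2$ defines finite maps $S^n\A^2\times\cU_k\to\cU_{k+n}$.
\item The space $\cU_k$ has a stratification indexed by partitions $\lambda=(n_1,\dots,n_s)$ with $|\lambda|\le k$. The stratum $S_\lambda$ consists of the pairs $(E,\sum n_ix_i)$, with $E\in M_{k-|\lambda|}$ and with distinct points $x_i\in\A^2$. The strata are connected and of even complex dimension. The stratification is locally trivial \cite[\S3.2--3.3]{Nak2}.
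\item Let $\IC_k$ be the perverse intersection cohomology sheaf of $\cU_k$. Then $H^*(\cU_k,\IC_k)$ lies in the degrees $-4m$, and
\begin{align}\label{IHBetti}
\dim H^{-4m}(\cU_k,\IC_k)=\#\{\text{partitions of $k$ into $m$ parts}\}.
\end{align}
See \cite[Theorem 7.10]{BFG} or \cite[\S3]{NY}.
\end{itemize}

For $k\geq1$, we write $\Delta=S_{(k)}\cong\A^2$ for the closed stratum. We put $\cU=\bigsqcup_k\cU_k$ and $\IC=\bigoplus_k\IC_k$.

\subsection{Factorization}\label{FactorizationSection}
Suppose $B_1=B_1'\oplus B_1''$, where the two blocks have sizes $k',k''$ and have no common eigenvalue. The diagonal blocks of $B_2$, together with the components of $I$ and $J$, form two ADHM data. The ADHM equation determines the off-diagonal blocks of $B_2$ uniquely from these. We obtain \'etale maps
\begin{align}\label{Factorization}
(\cU_{k'}\times\cU_{k''})_{\mathrm{disj}}\to\cU_{k'+k''},\qquad(\cG_{k'}\times\cG_{k''})_{\mathrm{disj}}\to\cG_{k'+k''},
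\end{align}
where the subscript means that the spectra of $B_1'$ and $B_1''$ are disjoint (c.f. \cite{BFG,BFN}). These maps are associative and symmetric. They respect stability, costability, the map $\pi$, the stratifications, and the addition of points. The bundle $\cV$ pulls back to the direct sum of the two tautological bundles.

Call a point $(E,\sum n_ix_i)$ of $S_\lambda$ {\bf generic} if the first coordinates of the $x_i$ are distinct and are not eigenvalues of the matrix $B_1$ of $E$. Generic points form a dense open subset of $S_\lambda$. Near such a point, factorization identifies $\cU_k$ with
\begin{align}\label{Chart}
M_{k-|\lambda|}\times\cU_{n_1}\times\dots\times\cU_{n_s}.
\end{align}
By (\ref{IHBetti}) and the contraction principle, all stalks of $\IC_k$ therefore lie in even degrees.

\subsection{Convolution}
For complexes on $S^n\A^2$ and $\cU_k$, we write $\star$ for the direct image of their exterior product in $\cU_{k+n}$. The same construction makes complexes on $\bigsqcup_nS^n\A^2$ into a symmetric monoidal category. Let $\cE_n$ be the perverse sheaf $\Q[2]$ on the small diagonal $\A^2\subset S^n\A^2$, and let $\cE=\bigoplus_{n\ge1}\cE_n$.

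\begin{Definition}
For $q\ge0$, let $P_q=\Lambda^q\cE\star\IC$. This is a perverse sheaf on $\cU$.
\end{Definition}

The addition maps are finite. Hence $P_q$ is the direct sum, over partitions $\lambda$ with exactly $q$ parts, of the intersection cohomology sheaves of $S_\lambda$ with coefficients in the sign character of the group that permutes equal parts. For the same reason, $P_q$ is self-dual and its stalks lie in even degrees.

\section{Fock Space and the Virasoro Operators}

In this section we construct morphisms $\rho_n:\cE_n\star\IC_k\to\IC_{k+n}[2]$ and compute their effect on cohomology. The construction follows Lehn \cite{Le}. The resulting Virasoro action is a special case of the one in \cite{SV,MO,BFN}. What we need is its form as a map of sheaves, and its non-equivariant limit.

\subsection{The Operators}
Let $\cP_k=\pi_*\Q[4k]$. This is a semisimple perverse sheaf, and $\IC_k$ is its only summand with full support. We thus have canonical maps $\inc:\IC_k\to\cP_k$ and $\pr:\cP_k\to\IC_k$.

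Consider the triples $(x,E,E')\in\A^2\times\cG_k\times\cG_{k+n}$ such that $E$ is locally free, $E'\subset E$, and $E/E'$ is supported at $x$. The closure of this locus is Baranovsky's correspondence \cite{Ba}. It is half dimensional and lies in the fiber product over $\cU_{k+n}$. By \cite[\S8.6]{CG}, its class defines a morphism of perverse sheaves
\begin{align*}
\beta_n:\cE_n\star\cP_k\to\cP_{k+n}.
\end{align*}
The source is supported on the boundary, so $\pr\circ\beta_n=0$. Multiplication by $c_1(\cV)$ is a morphism $\cP_k\to\cP_k[2]$.

\begin{Definition}
We set $\rho_n=\pm\frac1n\,\pr\circ c_1(\cV)\circ\beta_n\circ\inc$. The sign depends only on $n$, and it is fixed after Proposition \ref{FockProposition}.
\end{Definition}

\begin{Lemma}\label{RhoFactorizes}
Under factorization, $\rho_n$ pulls back to $\rho_n\boxtimes1+1\boxtimes\rho_n$.
\end{Lemma}

\begin{proof}
In terms of ADHM data, $E$ is the quotient of $E'$ by an invariant subspace of $\ker J$ on which $B_1$ and $B_2$ each have a single eigenvalue. Such a subspace lies in one of the two blocks. So $\beta_n$ pulls back to $\beta_n\boxtimes1+1\boxtimes\beta_n$. The class $c_1(\cV)$ is also a sum of two terms, while $\pr$ and $\inc$ pull back to products. The cross terms vanish because $\pr\circ\beta_n=0$.
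\end{proof}

\subsection{Fermionic Fock Space}
Let $\T=\C^*\times\C^*$ act with weights $(\epsilon,-\epsilon)$ on $\A^2$ and with weights $(a,-a)$ on the framing. All of the morphisms above are equivariant. Put $R=\Q[\epsilon,a]$ and $\K=\Q(\epsilon,a)$. The fixed points of $\T$ on $\cG_k$ are indexed by pairs of partitions $(\mu,\nu)$ of total size $k$.

Let $\Fock=\K[p_1,p_2,\dots]$ be the ring of symmetric functions, with the bilinear form for which the Schur functions $s_\mu$ are orthonormal. This is the charge zero part of Fermionic Fock space, and the $s_\mu$ are the basis of Maya diagrams used in \cite{Mu}. Write $c(\mu)$ for the sum of the contents of the boxes of $\mu$.

\begin{Proposition}[\cite{MO,Va}]\label{FockProposition}
There is an isometry
\begin{align*}
\bigoplus_kH^*_\T(\cG_k)\otimes_R\K\;\cong\;\Fock\otimes\Fock
\end{align*}
with the following properties. The class $c_1(\cV)$ acts on $s_\mu\otimes s_\nu$ by the scalar $\epsilon\,(c(\mu)+c(\nu))+a\,(|\mu|-|\nu|)$. The morphism $\beta_n$, evaluated on $1\in H^*_\T(\A^2)$, acts as multiplication by $\pm\epsilon^{-1}(p_n\otimes1+1\otimes p_n)$.
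\end{Proposition}

Let us indicate how this follows from the references. By \cite[Theorem 12.2.1]{MO}, the stable envelope from a product of two Hilbert schemes intertwines $\beta_n$ with the sum of the two Nakajima operators. Our torus preserves the symplectic form, so the stable envelope is diagonal in the fixed point basis \cite[\S3.7]{MO}. The normalized fixed point classes of a Hilbert scheme are the Schur functions \cite{Va}. The tangent weights at a fixed point of $\cG_k$ come in $2k$ opposite pairs, so the normalized classes are orthonormal. Finally, the eigenvalue of $c_1(\cV)$ is the sum of the weights of the fiber of $\cV$.

We use the sign in the proposition as the sign in the definition of $\rho_n$.

For $n>0$, let $\alpha_{-n}=p_n$ and $\alpha_n=n\,\partial/\partial p_n$. Write $\alpha_n'$ and $\alpha_n''$ for these operators on the two factors, and set $\alpha_0'=-\alpha_0''=a/\epsilon$. Put $b_n=\alpha_n'+\alpha_n''$ and $g_n=\alpha_n'-\alpha_n''$. The operators $b_m$ commute with the operators $g_n$. Define
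\begin{align*}
L_n=\frac14\sum_{i+j=n}{:}\,g_ig_j\,{:}\;.
\end{align*}
These satisfy the Virasoro relations with central charge $1$. The adjoint of $L_n$ is $L_{-n}$, and $L_0=a^2/\epsilon^2+k$ on the charge $k$ part of $\K[g_{-1},g_{-2},\dots]$.

Put
\begin{align*}
V_R=H^*_\T(\cU,\IC),\qquad V_R^c=H^*_{\T,c}(\cU,\IC).
\end{align*}
By (\ref{IHBetti}), these are free $R$-modules, and their quotients by $(\epsilon,a)$ are the non-equivariant groups. They have the same localization $V_\K\subset\Fock\otimes\Fock$, in which they are dual lattices.

\begin{Lemma}\label{RhoIsVirasoro}
We have $V_\K=\K[g_{-1},g_{-2},\dots]$. The morphism $\rho_n$, evaluated on $1\in H^*_\T(\A^2)$, acts on $V_\K$ as $L_{-n}$.
\end{Lemma}

\begin{proof}
The summand $\IC_k$ of $\cP_k$ is orthogonal to the summands supported on the boundary. So $V_\K$ is orthogonal to the images of all the $b_{-n}$ with $n>0$, which means that it lies in $\K[g_{-1},g_{-2},\dots]$. The dimensions agree by (\ref{IHBetti}). It follows that $\pr$ acts as the orthogonal projection onto this subspace.

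The operator on $\Fock$ with eigenvalues $c(\mu)$ is the cut-and-join operator
\begin{align*}
\frac12\sum_{i,j>0}\left(\alpha_{-i}\alpha_{-j}\alpha_{i+j}+\alpha_{-i-j}\alpha_i\alpha_j\right).
\end{align*}
Taking its commutator with $\alpha_{-n}$, and adding the contribution of $a(|\mu|-|\nu|)$, we get
\begin{align*}
\frac1{n\epsilon}\,[c_1(\cV),b_{-n}]=\frac12\sum_{i+j=-n}\left(\alpha_i'\alpha_j'+\alpha_i''\alpha_j''\right)=\frac14\sum_{i+j=-n}b_ib_j+L_{-n}.
\end{align*}
Now apply $\pr$. It kills the image of $b_{-n}$, so the left side becomes $\rho_n$. It also kills the image of each $b_ib_j$, because one of $i,j$ is negative.
\end{proof}

\subsection{The Non-Equivariant Limit}
Both $H^*(\cE_n)$ and $H^*_c(\cE_n)$ are one dimensional. They lie in degrees $-2$ and $2$ respectively. So $\rho_n$ defines an operator on each of $H^*(\cU,\IC)$ and $H^*_c(\cU,\IC)$.

\begin{Proposition}\label{LimitProposition}
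\begin{enumerate}
\item $H^*_c(\cU,\IC)\cong\Q[y_1,y_2,\dots]$, where $y_n$ has charge $n$ and degree $4$. For a suitable generator of $H^*_c(\cE_n)$, the operator $\rho_n$ is multiplication by $y_n$.
\item $H^*(\cU,\IC)\cong\Sym\cQ$, where $\Sym^m\cQ$ has degree $-4m$. The operator $\rho_n$ is the action of $e_n$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The class of the origin generates $H^*_{\T,c}(\A^2)$, and its image in $H^*_\T(\A^2)$ is $-\epsilon^2$. By Lemma \ref{RhoIsVirasoro}, the operator $Y_n=\epsilon^2L_{-n}$ therefore preserves $V_R^c$ and raises degrees by $4$. Consider the vectors
\begin{align*}
Y_{n_1}\cdots Y_{n_m}\cdot1\in V^c_R,\qquad n_1\ge\dots\ge n_m\geq 1.
\end{align*}
We have $Y_n=a\epsilon\,g_{-n}+(\text{terms independent of }a)$. Looking at the leading terms in $a$, we see that these vectors are linearly independent over $R$. By (\ref{IHBetti}) and duality, their $R$-span has the same Hilbert series as $V^c_R$ in each charge. So they form an $R$-basis of $V_R^c$. Since $[Y_m,Y_n]=\epsilon^2(n-m)Y_{m+n}$, the $Y_n$ commute modulo $(\epsilon,a)$. This proves (1).

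For $n,j>0$, the Virasoro relations give
\begin{align*}
[L_n,Y_j]=\begin{cases}
(n+j)\,Y_{j-n}&\text{if }j>n,\\
2n\,\epsilon^2L_0+\epsilon^2(n^3-n)/12&\text{if }j=n,\\
(n+j)\,\epsilon^2L_{n-j}&\text{if }j<n.
\end{cases}
\end{align*}
Recall that $\epsilon^2L_0=a^2+\epsilon^2k$ in charge $k$. By induction on the length of a monomial, $L_n$ preserves $V_R^c$. Modulo $(\epsilon,a)$, it acts as the derivation
\begin{align}\label{Derivation}
y_j\mapsto(n+j)\,y_{j-n},\qquad\text{where $y_i=0$ for $i\le0$}.
\end{align}
The action of $L_{-n}$ on the dual lattice $V_R$ is the transpose of this action of $L_n$. If $f_j$ is dual to $y_j$, the transpose of (\ref{Derivation}) is $f_j\mapsto(j+2n)f_{j+n}$. This proves (2).
\end{proof}

\section{The Direct Image of the Constant Sheaf}

\subsection{Chevalley-Eilenberg Morphisms}
Restriction to the diagonal of $\A^2\times\A^2$ gives a morphism $\cE_m\star\cE_n\to\cE_{m+n}[2]$. Let $c=(c_{mn})$ be any antisymmetric array of rational numbers. Multiplying the restriction maps by $c_{mn}$, we get a bracket $\Lambda^2\cE\to\cE[2]$. We insert this bracket and the action $\rho=(\rho_n)$ in formula (\ref{CE}), and we obtain morphisms
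\begin{align*}
\partial_c:P_q\to P_{q-1}[2].
\end{align*}
We do not assume the Jacobi identity. On $\cU_k$, only the $c_{mn}$ with $m+n\le k$ occur.

Under factorization, $\bigoplus_qP_q$ pulls back to its exterior square product $\bigoplus P_{q'}\boxtimes P_{q''}$. Two points in different factors never meet. Together with Lemma \ref{RhoFactorizes}, this shows that $\partial_c$ pulls back to $\partial_c\boxtimes1+(-1)^{q'}1\boxtimes\partial_c$. We express this by saying that $\partial_c$ is a {\bf derivation}.

\begin{Lemma}\label{CohomologyOfP}
\begin{enumerate}
\item $H^*(\cU,P_q)=\Lambda^q\fv\otimes\Sym\cQ$, with $\Lambda^q\fv\otimes\Sym^m\cQ$ in degree $-2q-4m$. The map induced by $\partial_c$ is given by (\ref{CE}), with $[e_m,e_n]$ replaced by $c_{mn}e_{m+n}$.
\item $H^*_c(\cU,P_q)=\Lambda^q\fv\otimes\Q[y_1,y_2,\dots]$, with the polynomials of degree $m$ in the $y_n$ contributing in degree $2q+4m$. Up to sign, $\partial_c$ induces the Koszul differential $e_n\mapsto y_n$.
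\end{enumerate}
\end{Lemma}

\begin{proof}
This follows from the K\"unneth formula and Proposition \ref{LimitProposition}. Restriction to the diagonal sends $1$ to $1$ in ordinary cohomology. It is zero on $H^8_c(\A^2\times\A^2)$, so the bracket does not contribute in (2).
\end{proof}

The next lemma says that morphisms of degree two can be compared locally.

\begin{Lemma}\label{Rigidity}
Let $P$ and $P'$ be direct summands of $P_q$ and $P_{q-1}$ on $\cU_k$.
\begin{enumerate}
\item Let $O$ be an open union of strata. A morphism $P|_O\to P'|_O[2]$ is zero if it vanishes near one point of each stratum of $O$.
\item Suppose that neither $P$ nor $P'$ has a summand supported on $\Delta$. Then a morphism $P\to P'[2]$ is zero if it vanishes away from $\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cR=R\mathcal{H}om(P,P')$, and let $i_S$ be the inclusion of a stratum $S$. Then $i_S^!\cR=R\mathcal{H}om(i_S^*P,i_S^!P')$. The complex $i_S^*P$ lies in degrees $\le-\dim S$. If $P$ has no summand with support $\overline S$, then by parity it lies in degrees $\le-\dim S-2$. Dually, $i_S^!P'$ lies in degrees $\ge-\dim S$, and in degrees $\ge-\dim S+2$ if $P'$ has no summand with support $\overline S$.

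The supports of the simple summands of $P$ and $P'$ are different, because the corresponding partitions have different numbers of parts. So $i_S^!\cR$ lies in degrees $\ge2$ for every $S$, and hence so does $\cR$. It follows that morphisms $P\to P'[2]$ over any open set are the sections of the sheaf $\mathcal{H}^2\cR$. This sheaf is locally constant along the strata, which are connected. This proves (1).

In case (2), the complex $i_\Delta^!\cR$ lies in degrees $\ge4$. So $\mathcal{H}^2\cR$ has no nonzero sections supported on $\Delta$.
\end{proof}

\subsection{The Perverse Cohomology Sheaves}
Let $j:M_k\to\cU_k$ be the inclusion, and put $K_k=j_*\Q[4k]$. The perverse truncations of $K_k$ give connecting morphisms
\begin{align*}
\delta:\pH^q(K_k)\to\pH^{q-1}(K_k)[2].
\end{align*}
Under factorization, $K_{k'+k''}$ pulls back to $K_{k'}\boxtimes K_{k''}$. By the K\"unneth formula, $\delta$ is a derivation.

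\begin{Theorem}\label{SheafTheorem}
The Hodge module $\pH^q(K_k)$ is pure of weight $4k+2q$. There are an antisymmetric array $c$ and isomorphisms
\begin{align*}
\pH^q(K_k)\cong P_q|_{\cU_k},
\end{align*}
compatible with factorization, under which $\delta=\partial_c$.
\end{Theorem}

We will see in the next section that $c_{mn}=n-m$.

\begin{proof}
We use induction on $k$, and at stage $k$ we choose the $c_{mn}$ with $m+n=k$. The case $k=0$ is trivial, so let $k\ge1$. Write $K=K_k$, and restrict the sheaves $P_q$ to $\cU_k$. Let $i:\Delta\to\cU_k$ be the inclusion, and let $u:O\to\cU_k$ be the inclusion of its complement.

Exactly one simple summand of the sheaves $P_q$ is supported on $\Delta$, namely the summand $\cE_k=\cE_k\star\IC_0$ of $P_1$. Let $P_q'$ be the sum of the other simple summands of $P_q$. Let $\partial':P_q'\to P'_{q-1}[2]$ be the corresponding component of $\partial_c$. It involves only the constants that have already been chosen.

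\medskip
\noindent{\it Step 1: away from $\Delta$.}
Let $S_\lambda\subset O$ be a stratum, with $\lambda=(n_1,\dots,n_s)$. All the $n_i$ are less than $k$, so the inductive hypothesis applies to each factor $\cU_{n_i}$ of the chart (\ref{Chart}). In that chart, $\pH^q(K)$ is pure of weight $4k+2q$. Every composition factor of $\pH^q(K)|_O$ is supported on the closure of a stratum, so it is seen in one of these charts. Hence $\pH^q(K)|_O$ is pure. It is therefore a direct sum of intersection cohomology sheaves of local systems on the strata.

We read off the local system on $S_\lambda$ over the generic points. On $\cU_{n_i}$, the only summand supported on the closed stratum is $\cE_{n_i}$, and it lies in perverse degree $1$. So the local system is zero unless $s=q$. If $s=q$, it is the exterior product of the $\cE_{n_i}$, and it is trivialized once the points $x_i$ are ordered. Each factor lies in odd degree, so a permutation of equal parts acts by its sign. This gives an isomorphism
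\begin{align*}
\pH^q(K)|_O\cong P_q'|_O.
\end{align*}
It is compatible with factorization, because this can be checked at generic points of strata, where it follows from associativity.

Both $\delta$ and $\partial_c$ are derivations, and they agree on the factors of (\ref{Chart}). So they agree near a generic point of each stratum of $O$. By Lemma \ref{Rigidity}(1), $\delta=\partial'$ on $O$.

\medskip
\noindent{\it Step 2: extension across $\Delta$.}
We have $K=u_*u^*K$, so there is a spectral sequence of Hodge modules
\begin{align*}
E_2^{a,q}=\pH^a(u_*u^*P_q')\;\Longrightarrow\;\pH^{a+q}(K).
\end{align*}
By parity, $i^!P_q'$ lies in even perverse degrees $\ge2$. The triangle $i_*i^!\to1\to u_*u^*$ then gives
\begin{align*}
E_2^{0,q}=P_q',\qquad E_2^{a,q}=i_*\pH^{a+1}(i^!P_q')\quad\text{for }a\ge1.
\end{align*}
The terms with $a\ge1$ are constant on $\Delta\cong\A^2$. By the contraction principle, the costalk of $E_2^{a,q}$ at $0$ is $H_c^{a+3}(\cU_k,P_q')$. By Step 1, the differential $d_2$ on these terms is induced by $\partial'$, up to sign.

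Lemma \ref{CohomologyOfP}(2) now identifies the terms with $a\ge1$. They form the charge $k$ part of the Koszul complex $\Lambda^*\fv\otimes\Q[y_1,y_2,\dots]$, with the basis vector $e_k\otimes1$ removed. The full Koszul complex is exact in positive charge. So the homology of what remains is spanned by $y_k$, which sits at $(a,q)=(1,0)$.

Every differential out of $E^{0,q}$ vanishes, because $P_q'$ has no quotient supported on $\Delta$. We conclude that $\pH^q(K)=P_q'$ for $q\ne1$, and that there is an exact sequence
\begin{align*}
0\to i_*\pH^2(i^!\IC_k)\to\pH^1(K)\to P_1'\to0.
\end{align*}
The first term has rank one on $\Delta$. Its costalk at $0$ is $H^4_c(\cU_k,\IC_k)$, which is pure of weight $4k+4$. So the first term has weight $4k+2$, as does $P_1'$. Thus $\pH^1(K)$ is pure, and it is isomorphic to $P_1'\oplus\cE_k=P_1$. We are still free to rescale the summand $\cE_k$.

\medskip
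\noindent{\it Step 3: the connecting morphisms.}
By Step 1 and Lemma \ref{Rigidity}(2), the components $P_q'\to P_{q-1}'[2]$ of $\delta$ are equal to $\partial'$. Two components remain.

The first is a morphism $\cE_k\to\IC_k[2]$. The space of such morphisms is one dimensional, because $i^!\IC_k$ lies in perverse degrees $\ge2$ and has rank one in degree $2$. By Proposition \ref{LimitProposition}(1), it is spanned by $\rho_k$. We claim that this component of $\delta$ is nonzero. Since $i^!K=0$, the spectral sequence with terms $\pH^a(i^!\,\pH^qK)$ converges to zero. Its term at $(a,q)=(2,0)$ is nonzero. The only differential that can kill it comes from the term at $(0,1)$, which is $\cE_k$. This proves the claim. We rescale $\cE_k$ so that this component of $\delta$ equals the corresponding component of $\partial_c$.

The second is a morphism $P_2\to\cE_k[2]$, that is, a morphism $i^*P_2\to\Q_\Delta[4]$. By Lemma \ref{CohomologyOfP}(1) and the contraction principle, $i^*P_2$ lies in degrees $\le-4$. In degree $-4$ it has the basis $e_m\wedge e_n\otimes1$, where $m<n$ and $m+n=k$. So the morphism is a unique linear combination of the restriction maps to the diagonal. We define the constants $c_{mn}$ with $m+n=k$ so that it equals the corresponding component of $\partial_c$.

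Now $\delta=\partial_c$ on $\cU_k$. Compatibility with factorization was checked in Step 1, since the images of the maps (\ref{Factorization}) with $k',k''>0$ lie in $O$.
\end{proof}

\section{The Cohomology of the Instanton Moduli Space}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
The perverse filtration of $K_k$ gives a spectral sequence of mixed Hodge structures
\begin{align*}
E_2^{a,q}=H^a(\cU_k,\pH^qK_k)\;\Longrightarrow\;H^{4k+a+q}(M_k,\Q).
\end{align*}
By Theorem \ref{SheafTheorem} and Lemma \ref{CohomologyOfP}(1), the page $E_2$ is the charge $k$ part of $\Lambda^*\fv\otimes\Sym\cQ$. The differential $d_2$ is given by (\ref{CE}) with structure constants $c_{mn}$.

These constants are now forced. Apply $d_2^2=0$ to the element $e_m\wedge e_n\otimes f_1$, in charge $m+n+1$. We get
\begin{align*}
c_{mn}\,e_{m+n}f_1=e_me_nf_1-e_ne_mf_1=(n-m)\,e_{m+n}f_1.
\end{align*}
Since $e_{m+n}f_1\ne0$, it follows that $c_{mn}=n-m$. Hence $E_3=H_*(\fv,\Sym\cQ)_k$.

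By Theorem \ref{SheafTheorem} and the contraction principle, $E_2^{a,q}$ is pure of weight $4k+2q+a$. The differential $d_r$ goes from $(a,q)$ to $(a+r,q-r+1)$, so it changes this number by $2-r$. Therefore $d_r=0$ for $r\ge3$.

Finally, $\Lambda^q\fv\otimes\Sym^m\cQ$ lies at $a=-2q-4m$. So it contributes to cohomological degree $4(k-m)-q$, with weight $4(k-m)$.
\end{proof}

\begin{Remark}
Taking Euler characteristics in Theorem \ref{MainTheorem} gives the generating function
\begin{align*}
\prod_{n\ge1}\frac{1-\sq^{2n}z^n}{1-\sq^{2n+2}z^n}
\end{align*}
for the virtual Poincar\'e polynomials of the $M_k$. This agrees with the point count obtained from the Betti numbers of Gieseker spaces and punctual Quot schemes \cite{NY}.
\end{Remark}

\section{Betti Numbers}

We first prove a vanishing theorem for the Gelfand-Fuks homology.

\begin{Proposition}\label{VanishingLine}
If $H_q(\fv,\Sym^m\cQ)_{m+w}\ne0$, then $w\ge q(m+1)+\binom q2$. Moreover, $H_0(\fv,\Sym^m\cQ)$ is one dimensional and has charge $m$.
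\end{Proposition}

\begin{proof}
The graded dual of the chain complex is the differential graded algebra
\begin{align*}
\Omega_1=\Lambda[\xi_1,\xi_2,\dots]\otimes\Q[y_1,y_2,\dots],
\end{align*}
where $\xi_n$ is dual to $e_n$. By (\ref{Derivation}), we have $dy_j=\sum_{n<j}(n+j)\,\xi_ny_{j-n}$, up to an overall sign. For $s\ge1$, let $\Omega_s$ be the quotient of $\Omega_1$ by the differential ideal $(y_1,\dots,y_{s-1})$. We will prove by induction on $q$, for all $s$ at once, that a nonzero class in $H^q(\Omega_s)$ of degree $m$ in the variables $y_j$ has charge at least
\begin{align}\label{ChargeBound}
sm+q(m+1)+\binom q2.
\end{align}

In $\Omega_s$, the element $y_s$ is closed, and
\begin{align*}
dy_{s+n}=(s+2n)\,y_s\,\xi_n+(\text{terms involving }\xi_1,\dots,\xi_{n-1}).
\end{align*}
So after inverting $y_s$, we may use the $dy_{s+n}$ as generators in place of the $\xi_n$. Thus $\Omega_s[y_s^{-1}]$ is the de Rham complex of a polynomial ring over $\Q[y_s^{\pm1}]$. Its cohomology is $\Q[y_s^{\pm1}]$, in cohomological degree zero. In particular, $H^0(\Omega_s)=\Q[y_s]$. This gives the case $q=0$ and the last claim of the proposition.

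Let $q\ge1$. Then $H^q(\Omega_s)$ is a quotient of $H^{q-1}(\Omega_s[y_s^{-1}]/\Omega_s)$. The complex $\Omega_s[y_s^{-1}]/\Omega_s$ is filtered by the order of the pole, with graded pieces $y_s^{-b}\,\Omega_{s+1}$ for $b\ge1$. So a nonzero class of degree $m$ and charge $k$ forces $H^{q-1}(\Omega_{s+1})$ to be nonzero in degree $m+b$ and charge $k+sb$, for some $b\ge1$. By induction,
\begin{align*}
k+sb\ge(s+1)(m+b)+(q-1)(m+b+1)+\binom{q-1}2.
\end{align*}
Since $b\ge1$, this implies (\ref{ChargeBound}).
\end{proof}

\begin{Lemma}\label{FirstHomology}
Let $1\le w\le 2m+2$. Then $H_q(\fv,\Sym^m\cQ)_{m+w}=0$ for $q\ne1$. For $q=1$, this group is one dimensional if $w\ge m+1$, and it is zero otherwise.
\end{Lemma}

\begin{proof}
The vanishing for $q\ne1$ follows from Proposition \ref{VanishingLine}. The graded Euler characteristic of the chain complex is
\begin{align*}
\sum_{q,w}(-1)^q\dim H_q(\fv,\Sym^m\cQ)_{m+w}\,x^w=\frac{\prod_{n\ge1}(1-x^n)}{\prod_{n=1}^m(1-x^n)}=\prod_{n>m}(1-x^n).
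\end{align*}
Modulo $x^{2m+3}$, this is $1-x^{m+1}-\dots-x^{2m+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BettiTheorem}]
Write $k=m+w$. By Theorem \ref{MainTheorem}, the group $H_q(\fv,\Sym^m\cQ)_k$ contributes to degree $i=4w-q$. The case $q=0$ gives only $H^0(M_k,\Q)$.

Let $q\ge1$. Then $i\le4k-1$. Substituting $m=k-w$ in Proposition \ref{VanishingLine} gives $w\ge qk/(q+1)+q/2$, so
\begin{align*}
i\ge\frac{4qk}{q+1}+q.
\end{align*}
The right side increases with $q$. It equals $2k+1$ for $q=1$, and $8k/3+2$ for $q=2$. This proves (1).

It also shows that only $q=1$ contributes in the range of (2). There $i=4w-1$, and the condition $i<8k/3+2$ says that $3w\le2k+2$. Equivalently, $w\le2m+2$, and this forces $m\ge0$. The condition $w\ge m+1$ says that $i>2k$. So (2) follows from Lemma \ref{FirstHomology}.

The weight $4k$ corresponds to $m=0$, that is, to trivial coefficients. Goncharova's theorem \cite{Go} states that for $q\ge1$ the space $H_q(\fv,\Q)$ is two dimensional, with one class in each of the charges $(3q^2-q)/2$ and $(3q^2+q)/2$. This proves (3).
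\end{proof}

The smallest integer $i>2k$ with $i\equiv3\pmod4$ is $4\lfloor k/2\rfloor+3$, and it lies in the range of part (2). This proves the corollary in the introduction. For $k\le5$, every pair $(m,w)$ with $m,w\ge1$ is covered by Lemma \ref{FirstHomology}. Together with part (3), this gives the table of Poincar\'e polynomials.

\end{document}
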